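\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\darg}{\operatorname{darg}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
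\newcommand{\Ind}{\operatorname{Ind}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the $K_4$ group of curves of gonality at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Beilinson's regulator on $K_4 \otimes \R$ is surjective for every curve of gonality at most $7$ over a number field. This covers all curves of genus at most $12$ and, through Prym varieties, all abelian varieties of dimension at most $5$. The elements come from a $4$-parameter family of cochains in the weight $3$ polylogarithmic complex, whose boundaries are cancelled using smooth values of two resultants.
\end{abstract}

\maketitle

\section{Introduction}

Borel determined the ranks of the higher $K$-groups of a number field by showing that the regulator maps them onto lattices. Beilinson's conjectures \cite{Bei84} predict a similar picture for varieties over number fields, but already for curves neither inequality on the rank is known in general. Let $X$ be a curve of genus $g$ over a number field $k$; curves are always smooth, projective and geometrically connected. Write $X(\C)$ for the complex points of $X \times_\Q \C$, and $(\cdot)^+$ for invariants under complex conjugation. The regulator
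\begin{equation} \label{eq reg}
r_B \colon K_4^{(3)}(X) \otimes \R \to H^1(X(\C),\R(2))^+
\end{equation}
should be an isomorphism. Its target has dimension $g[k:\Q]$.

This article is about the surjectivity of \eqref{eq reg}. It is known for modular curves over abelian fields \cite{Bei86} and for certain elliptic curves with complex multiplication \cite{Den89}. Explicit elements have been built in the polylogarithmic complex by De Jeu for some elliptic curves \cite{Jeu96}, by Brunault for modular curves \cite{Bru}, and by Brunault, Lilienfeldt and Nemoto for Fermat curves \cite{BLN}. These constructions depend on special features of the curve, such as cusps or torsion points. Brunault raises the problem of finding elements on other curves, where it is not clear which functions to start from \cite[Sections 4.2 and 9.2]{Bru}. Our main result requires no special points and no condition on the number field.

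\begin{theorem} \label{thm main}
Let $X$ be a curve of genus $g$ over a number field $k$. Assume that $X$ has gonality at most $7$ over $\Qb$, which is always the case if $g \le 12$. Then \eqref{eq reg} is surjective. In particular, $K_4(X)$ has rank at least $g[k:\Q]$.
\end{theorem}

The theorem applies, for example, to all smooth plane curves of degree at most $8$, and to the modular curves $X_1(N)$ with $N \le 26$ over arbitrary number fields.

\begin{corollary} \label{cor ab}
For every abelian variety $A$ of dimension at most $5$ over a number field, the regulator $K_4^{(3)}(A) \otimes \R \to H^1(A(\C),\R(2))^+$ is surjective.
\end{corollary}

We do not reach arbitrary curves, and we prove nothing about injectivity or $L$-values. Both statements follow from a theorem in which the gonality is unbounded.

\begin{definition}
A curve has a \emph{$4$-term equation} if its function field over $\Qb$ is generated by two functions $t,y$ satisfying
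\[
\mathsf{P}(t,y) = \sum_{i=0}^3 \mathsf{f}_i(t)\,\mathsf{g}_i(y) = 0,
\]
where $\mathsf{P}$ is a non-zero polynomial and the maps $\mathsf{f},\mathsf{g} \colon \PP^1 \to \PP^3$ are birational onto their images.
\end{definition}

\begin{theorem} \label{thm 4term}
If $X$ has a $4$-term equation, then \eqref{eq reg} is surjective.
\end{theorem}

The proof goes as follows. A $4$-term equation can be rewritten in many ways by changing coordinates in $\PP^3$. We use a $4$-dimensional unipotent group of such changes to define cochains $\xi(s)$ in the weight $3$ polylogarithmic complex. They are not cocycles. However, each term of the boundary is the product of a constant and of a symbol which is independent of one of the four parameters. So the boundary can be cancelled through multiplicative relations between constants, and these are abundant when two resultants take values with only small prime factors.

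It is harder to show that the resulting cocycles have independent regulators. If they did not, some regulator integral would be a sum of local terms, indexed by the primes dividing the resultants. We show that these local terms are almost orthogonal to each other. This leaves a purely archimedean identity, which we exclude by a monodromy computation.

Our cochains start from the symbol $\{U\}_2 \otimes V + \{V\}_2 \otimes U$, of a kind familiar from Mahler measures \cite{Lal15}, and correct it by triangulations as in \cite{Bru}. Producing polylogarithmic cocycles by counting solutions of $S$-unit equations goes back to Zagier \cite{Zag91}. The orthogonality argument is in the spirit of Garland's method \cite{Gar73} and of the theory of additive functions \cite{Ell85}. We average over an auxiliary polynomial as in \cite{BST}, and our large sieve follows the method of \cite{DK00}.

\subsection{Overview}
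Section \ref{sec 4term} deduces Theorem \ref{thm main} and Corollary \ref{cor ab} from Theorem \ref{thm 4term}. Section \ref{sec complex} recalls the polylogarithmic complex. We define the cochains and compute the monodromy of their regulators in Section \ref{sec family}. Section \ref{sec smooth} contains the analytic number theory, and Theorem \ref{thm 4term} is proved in Section \ref{sec construction}. We end with some open questions in Section \ref{sec persp}.

\section{Curves with a $4$-term equation} \label{sec 4term}

\begin{lemma} \label{lem descent}
Let $Y$ be a smooth projective geometrically connected variety over $k$. Assume that over a finite extension of $k$, the Albanese variety of $Y$ is an isogeny factor of a product of Jacobians of curves $X_i$ for which \eqref{eq reg} is surjective. Then \eqref{eq reg} is surjective for $Y$.
\end{lemma}

\begin{proof}
Over the extension, divisors on the $X_i \times Y$ give a surjection $\bigoplus H^1(X_i) \to H^1(Y)$. The trace down to $k$ is also surjective on cohomology. Both operations act on $K_4^{(3)}$, compatibly with the regulator.
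\end{proof}

The next proposition uses the classical Bring--Jerrard form of the equation of degree $7$.

\begin{proposition} \label{pro septic}
Every curve of gonality at most $7$ over $\Qb$ has a $4$-term equation.
\end{proposition}

\begin{proof}
The function field is a factor of an \'etale algebra $\mathcal{A}$ of degree $7$ over $\Qb(t)$. Let $Y \subset \PP(\mathcal{A})$ be defined by $\operatorname{Tr} z = \operatorname{Tr} z^2 = \operatorname{Tr} z^3 = 0$. At a singular point the seven geometric coordinates would take at most two values, which the first two equations forbid. So $Y$ is a smooth Fano threefold, hence rationally connected.

For $z$ in $Y$, the characteristic polynomial is $z^7+c_4z^3+c_5z^2+c_6z+c_7$. If $c_6c_7 \neq 0$, then $y = c_6z/c_7$ satisfies
\begin{equation} \label{eq septic}
y^7+\phi_1y^3+\phi_2y^2+\phi_3\cdot(y+1) = 0,
\end{equation}
and $\phi = (\phi_1,\phi_2,\phi_3)$ is a dominant rational map from $Y$ to $\mathbf{A}^3$. Take a smooth projective model $\mathcal{Y} \to \PP^1$ of $Y$. Let $\mathcal{Y}^0$ be a dense open subset on which $(t,\phi)$ is \'etale, $c_6c_7 \neq 0$, and \eqref{eq septic} has simple roots.

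There are sections of $\mathcal{Y}$ with ample normal bundle which meet $\mathcal{Y}^0$ (\cite{GHS03}, \cite[IV.6]{Kol96}). They form a smooth variety $M$, on which evaluation at any two distinct points of $\PP^1$ is smooth. So the triples $(\sigma,t_1,t_2)$ with $t_1 \neq t_2$, $\sigma(t_i) \in \mathcal{Y}^0$ and $\phi\sigma(t_1) = \phi\sigma(t_2)$ have codimension $3$ in $M \times \PP^1 \times \PP^1$, and do not dominate $M$. For general $\sigma$, the map $\phi\sigma$ is therefore birational onto its image. The corresponding $y$ generates $\mathcal{A}$, and \eqref{eq septic} is a $4$-term equation.
\end{proof}

A curve of genus $g$ has gonality at most $\lfloor (g+3)/2 \rfloor$, so Theorem \ref{thm 4term} implies Theorem \ref{thm main}. Over $\Qb$, an abelian variety of dimension at most $5$ is isogenous to a principally polarised one. By \cite{Bea77}, the latter is the Prym variety of an admissible double cover of a curve of arithmetic genus at most $6$. The components of the cover have genus at most $11$, so Corollary \ref{cor ab} follows from Lemma \ref{lem descent}.

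\begin{example}
The Klein quartic and the Fermat curves appear in the list of \cite[Section 9.2]{Bru}. They have the $4$-term equations $t^3y+y^3+t = 0$ and $(t^N+y^N-1)(t-y) = 0$.
\end{example}

\section{The polylogarithmic complex} \label{sec complex}

We follow the conventions of \cite[Sections 4 and 6]{Bru}. For a field $F$, a \emph{cochain} is an element of $B_2(F) \otimes F^\times_\Q$. Its boundary in $\Lambda^3F^\times_\Q$ is given by $\delta(\{f\}_2 \otimes g) = (1-f) \wedge f \wedge g$. On a curve, its residue at a point $\zeta$ is given by $\Res_\zeta(\{f\}_2 \otimes g) = \operatorname{ord}_\zeta(g)\{f(\zeta)\}_2$.

Let $D$ be the Bloch--Wigner dilogarithm, and put $\alpha(f,g) = \log|g|\dlog|f| - \log|f|\dlog|g|$. Goncharov's forms \cite{Gon02}
\begin{align*}
\rho(\{f\}_2 \otimes g) &= -D(f)\darg g - \tfrac13\log|g|\,\alpha(1-f,f), \\
r(f_1 \wedge f_2 \wedge f_3) &= \sum_{\text{cyclic}} \log|f_1|\bigl(\darg f_2 \wedge \darg f_3 - \tfrac13\dlog|f_2| \wedge \dlog|f_3|\bigr)
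\end{align*}
satisfy $d\rho(\xi) = r(\delta\xi)$ on any complex manifold. On a curve, the integral of $\rho(\xi)$ along a circle shrinking to $\zeta$ tends to $-2\pi D(\Res_\zeta\xi)$.

\begin{theorem}[De Jeu, Goncharov] \label{thm DJ}
Let $\xi$ be a cocycle over $k(X)$ whose residues all vanish. Then the class of $\rho(\xi)$ in $H^1(X(\C),\R)$ lies in the image of \eqref{eq reg}.
\end{theorem}

Indeed, De Jeu attaches to $\xi$ an element of $K_4^{(3)}(X) + K_3^{(2)}(k) \cup k(X)^\times$, see \cite[Corollary 5.4]{Jeu96} and \cite[Lemma 5.2]{Jeu00}. The regulator of its first component pairs with holomorphic forms as $\pm2\rho(\xi)$ does, see \cite[Theorems 2 and 3.5, Remark 3.7]{Jeu00} and \cite[Theorem 3.3]{Gon96}. These pairings determine a real cohomology class.

We will integrate in families. Let $\gamma$ be a loop on a Riemann surface with base point $\zeta_0$, and let $\Delta$ be a polydisc. For $f,g$ holomorphic and invertible near $\gamma \times \Delta$, put
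\[
C_\gamma(f,g) = \int_\gamma \log f\,\dlog g - \log g(\zeta_0)\int_\gamma \dlog f.
\]
This is the usual regulator of $\{f,g\}$, and it is holomorphic on $\Delta$. Up to additive constants, it is bimultiplicative and depends only on the homology class of $\gamma$. For a small circle it is $2\pi i$ times a logarithm of the tame symbol. We extend it linearly to cycles.

\begin{lemma} \label{lem fibre}
If $u$ is holomorphic and invertible on $\Delta$, then
\[
\int_\gamma r(f \wedge g \wedge u) = \Re\bigl(C_\gamma(f,g)\dlog u\bigr) - d\bigl(b_\gamma(f,g)\log|u|\bigr),
\]
where $b_\gamma(f,g) = \Re C_\gamma(f,g) + \frac13\int_\gamma\alpha(f,g)$, and fibre integration is normalised to commute with $d$.
\end{lemma}

\begin{proof}
With $\eta = \log|f|\darg g - \log|g|\darg f$, we have
\[
r(f \wedge g \wedge u) = \eta \wedge \darg u - \log|u|\Re(\dlog f \wedge \dlog g) - \tfrac13 d\bigl(\log|u|\,\alpha(f,g)\bigr).
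\]
Now use $\int_\gamma\eta = \Im C_\gamma$ and $\int_\gamma\dlog f \wedge \dlog g = dC_\gamma$.
\end{proof}

\section{A family of cochains} \label{sec family}

From now on, $X$ has positive genus and a $4$-term equation. Then $\mathsf{f}$ and $\mathsf{g}$ have degrees $e,e' \ge 2$. By Lemma \ref{lem descent}, we may enlarge $k$ freely.

\subsection{Deforming the equation}
View $\mathsf{g}$ as a family of planes in $\PP^3$. After homographies, $t$ and $y$ both have a pole at a chosen general point of $X$. The point $\mathsf{f}(\infty)$ then lies on the plane $\mathsf{g}(\infty)$. Take a general line through this point in this plane, and general coordinates in which the line is given by the vanishing of the last two. Write
\[
\mathsf{f} = (f_1^*,f_2^*,f_1,f_2), \qquad \mathsf{g} = (g_1,g_2,g_1^*,g_2^*).
\]
Then $\deg f_j < e$ and $\deg g_i < e'$. Each triple $(f_i^*,f_1,f_2)$ or $(g_j^*,g_1,g_2)$ is a projection from a general point of $\PP^3$ or of its dual. Therefore
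\begin{equation} \label{eq nets}
\text{each triple has no base point and maps $\PP^1$ birationally to a plane curve of degree $\ge 2$.}
\end{equation}
We may also assume that the two functions $(f_1/f_2)(g_1/g_2)^{\pm1}$ are non-constant on $X$.

For a $2 \times 2$ matrix $s = (s_{ij})$, define
\[
\ell_i(t) = f_i^* + s_{i1}f_1 + s_{i2}f_2, \qquad v_j(y) = g_j^* - s_{1j}g_1 - s_{2j}g_2.
\]
Their leading coefficients do not depend on $s$, and
\begin{equation} \label{eq key}
\mathsf{P} = \ell_1g_1 + \ell_2g_2 + f_1v_1 + f_2v_2.
\end{equation}
Put $i' = 3-i$ and $j' = 3-j$. The essential point is that the pair $(\ell_i,v_j)$ does not depend on $s_{i'j'}$. We denote by $a_i$ any root of $\ell_i$, and by $b_j$ any root of $v_j$. Let $\mathcal{R}_1(s)$ be the resultant of $\ell_1,\ell_2$, and $\mathcal{R}_2(s)$ that of $v_1,v_2$.

\begin{lemma}
The polynomials $\mathcal{R}_1,\mathcal{R}_2$ are absolutely irreducible, involve all four variables, and are not proportional.
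\end{lemma}

\begin{proof}
The pairs $(s,a)$ with $\ell_1(a) = \ell_2(a) = 0$ form a bundle of affine planes over an open subset of the line, so the zero locus of $\mathcal{R}_1$ is irreducible. By \eqref{eq nets}, prescribing two roots or a double root leaves at most one choice for $\ell_i$, with finitely many exceptions. So at a general zero of $\mathcal{R}_1$ there is exactly one common root $a$, it is simple for both polynomials, and $f_1f_2(a) \neq 0$. All four partial derivatives of $\mathcal{R}_1$ are then non-zero. The same applies to $\mathcal{R}_2$.

At a common zero of $\mathcal{R}_1,\mathcal{R}_2$, the common roots $a,b$ satisfy $\mathsf{P}(a,b) = 0$ by \eqref{eq key}, and they confine $s$ to a line. So the common zeros have dimension at most $2$.
\end{proof}

We also write $(s_1,s_2,s_3,s_4)$ for $(s_{11},s_{12},s_{21},s_{22})$. Enlarge $k$ so that the splitting fields of the $\mathcal{R}_\nu$ over $k(s_1,s_2,s_3)$ are regular over $k$. Then translate $s$ by a general vector of $k^4$, which preserves \eqref{eq nets}. We get $\mathcal{R}_\nu(0) \neq 0$, and the conjugates of $\mathcal{R}_1,\mathcal{R}_2$ over $\Q$ are pairwise non-proportional. Define
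\[
H_\nu = \Nm_{k/\Q}\bigl(\mathcal{R}_\nu/\mathcal{R}_\nu(0)\bigr), \qquad H = H_1H_2.
\]
We fix a general point $s^0 \in \R^4$ and a small polydisc $\Delta$ centred at $s^0$.

\subsection{Definition of the cochains}

\begin{definition}
Let $U = -\ell_1g_1/\ell_2g_2$ and $V = -f_1v_1/f_2v_2$. We put
\[
\xi(s) = \Bigl(\{U\}_2 - \sum_{a_1,a_2}\Bigl\{\frac{t-a_2}{a_1-a_2}\Bigr\}_2\Bigr) \otimes V + \Bigl(\{V\}_2 - \sum_{b_1,b_2}\Bigl\{\frac{y-b_2}{b_1-b_2}\Bigr\}_2\Bigr) \otimes U.
\]
\end{definition}

An expression in four variables is called \emph{degenerate} if it is a sum of terms each of which is independent of one of them. Let $u$ run over the differences $a_1-a_2$ and $b_1-b_2$. Accordingly, put $\kappa_u = V \wedge \frac{t-a_1}{t-a_2}$ or $\kappa_u = U \wedge \frac{y-b_1}{y-b_2}$.

\begin{proposition} \label{pro boundary}
Up to a degenerate sum of symbols, $\delta\xi(s) = \sum_u \kappa_u \wedge u$.
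\end{proposition}

\begin{proof}
By \eqref{eq key}, we have $(1-U)/(1-V) = -f_2v_2/\ell_2g_2$ on $X$. Hence
\[
\delta(\{U\}_2 \otimes V + \{V\}_2 \otimes U) = \ell_1g_1 \wedge \ell_2g_2 \wedge V + f_1v_1 \wedge f_2v_2 \wedge U.
\]
Up to degenerate terms, this is $\sum(t-a_1) \wedge (t-a_2) \wedge V + \sum(y-b_1) \wedge (y-b_2) \wedge U$. Finally, for $f = \frac{t-a_2}{a_1-a_2}$ we have $(1-f) \wedge f = (t-a_1) \wedge (t-a_2) - \frac{t-a_1}{t-a_2} \wedge (a_1-a_2)$.
\end{proof}

We will take three parameters rational, and the last one algebraic of some degree $d$. An \emph{admissible point} is a quadruple $x = (s_1,s_2,s_3,P)$, where $s_i \in \Q$ and $P \in \Q[z]$ is monic of degree $d$ with real roots $z_1 < \dots < z_d$, such that all the points $x^r = (s_1,s_2,s_3,z_r)$ lie in $\Delta$. The cochain $\xi(x) = \sum_r\xi(x^r)$ is Galois invariant over $k$.

Let $\hat{x}_i$ be obtained by forgetting the $i$th coordinate of $x$. It defines a union of lines in $\mathbf{A}^4_\Q$, which meets $H = 0$ in the spectrum of an \'etale $\Q$-algebra $\mathcal{A}(\hat{x}_i)$. Let $\alpha$ be the class of the $i$th coordinate function in this algebra. Define units
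\[
\varepsilon_i(x) = s_i - \alpha \quad (i \le 3), \qquad \varepsilon_4(x) = P(\alpha).
\]
A finite real combination $\sum\mathsf{w}_x[x]$ of admissible points is \emph{balanced} if, for each $i$ and each value of $\hat{x}_i$, the points with this value satisfy $\sum\mathsf{w}_x = 0$ and $\sum\mathsf{w}_x \otimes \varepsilon_i(x) = 0$ in $\R \otimes \mathcal{A}(\hat{x}_i)^\times$.

\begin{corollary} \label{cor cocycle}
If $\sum\mathsf{w}_x[x]$ is balanced, then $\sum\mathsf{w}_x\,\delta\xi(x) = 0$.
\end{corollary}

\begin{proof}
Degenerate terms cancel by the first condition. Summing over one of the two roots, the part of the boundary involving the $a_i$ becomes a sum of terms $\pm f_jv_j \wedge (t-a_i) \wedge \ell_{i'}(a_i)$. The first two entries are independent of $s_{i'j'}$, and
\begin{equation} \label{eq factor}
\ell_{i'}(a_i) = f_{j'}(a_i)\,(s_{i'j'} - \alpha),
\end{equation}
where $\alpha$ is a root of $\mathcal{R}_1$ in this variable. So these terms cancel by the two conditions. The $b_j$ are treated in the same way.
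\end{proof}

\subsection{The regulator integrals}
We now consider all objects on all components of $X(\C)$ at once. The zeros of the $\ell_i$ and $v_j$ are called \emph{moving points}. They are simple and distinct for $s \in \Delta$. The zeros of the $f_j,g_i$ and the poles of $t,y$ are called \emph{fixed points}. The residues of $\xi(s)$ are supported on these points, and we write $[\zeta]$ for a small circle around $\zeta$. We only use cycles $\gamma$ avoiding the singularities of $\rho(\xi(s))$ for $s \in \Delta$, shrinking $\Delta$ if necessary.

Let $\omega_\gamma = \sum_u C_\gamma(\kappa_u)\dlog u$. For $I \subset \{1,2,3,4\}$, let $p_I \colon \Delta \to \Delta$ replace the coordinates in $I$ by those of $s^0$. The operator $\square = \sum_I(-1)^{|I|}p_I^*$ kills every form pulled back from three variables.

\begin{proposition} \label{pro Phi}
The form $\square\omega_\gamma$ has a holomorphic primitive $\Phi_\gamma$ on $\Delta$. For a real cycle $\gamma$,
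\[
\int_\gamma\rho(\xi(s)) = \Re\Phi_\gamma(s) + c_0(s) + \sum_u c_u(s)\log|u|
\]
with $c_0$ and the $c_u$ degenerate. A formula of the same shape, with $\gamma = [\zeta]$, holds for $-2\pi D(\Res_\zeta\xi(s))$.
\end{proposition}

\begin{proof}
The functions $b_\gamma(\kappa_u)$ are degenerate. Let $R = \int_\gamma\rho(\xi) + \sum_u b_\gamma(\kappa_u)\log|u|$. Lemma \ref{lem fibre} and Proposition \ref{pro boundary} give $d\,\square R = \Re\square\omega_\gamma$. A holomorphic $1$-form with closed real part is closed, and $R - \square R$ is degenerate. This proves the first two assertions. For the last one, apply Stokes' theorem to the disc bounded by $[\zeta]$. By Proposition \ref{pro boundary}, the integral of $r(\delta\xi)$ over this disc has the form $c_0 + \sum c_u\log|u|$.
\end{proof}

For real $s$ we have $2\Re\Phi_\gamma = \Phi_{\gamma+\bar\gamma}$, up to a linear combination of $1$ and the $\log u$.

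\subsection{Monodromy}
A \emph{cylinder} is a hypersurface of $\C^4$ each of whose components is independent of some variable. There is a cylinder $Z$ such that the $u$, the moving points, the $C_\gamma(\kappa_u)$ and the $p_I^*\omega_\gamma$ with $I \neq \emptyset$ continue holomorphically along all paths avoiding $Z$. We include in $Z$ all collisions of a moving point with another moving or fixed point, other than those along $H = 0$.

A \emph{meridian} is a loop avoiding $Z$ and $H = 0$ which goes from $\Delta$ to a general point of $H = 0$, turns once around it, and returns by the same path. We can always perturb a meridian so that it is contractible in the complement of a given cylinder. Continuation along a meridian adds constants to $\log u$ and $\Phi_\gamma$, which we call their \emph{periods}. Exactly one $u$ vanishes at the end of the meridian, and the period of $\Phi_\gamma$ is the value of $2\pi i\,C_\gamma(\kappa_u)$ there.

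\begin{proposition} \label{pro monodromy}
Let $\gamma_0$ be a cycle with non-zero class in $H_1(X(\C),\R)$. Then every non-trivial linear combination of $\Phi_{\gamma_0}$, of the $\Phi_{[\zeta]}$ with $\zeta$ moving, and of the $\log u$ has a non-zero period.
\end{proposition}

\begin{proof}
Suppose that all periods of $\Phi_\gamma + \sum c_u\log u$ vanish. We work on one component of $X(\C)$, and on the connected finite cover $S$ of the complement of $Z \cup \{H = 0\}$ on which the moving points are single-valued. By \eqref{eq nets}, monodromy is transitive on the pairs $(a_1,a_2)$. So every $u = a_1-a_2$ vanishes along a divisor above $H = 0$, and we obtain:

\smallskip
$(*)$ For every $u = a_1-a_2$, all determinations of $C_\gamma(\kappa_u)$ on $S$ take the same constant value along $u = 0$.
\smallskip

We first show that if $\gamma = \sum c_\zeta[\zeta]$, with $\zeta$ moving, satisfies $(*)$, then all $c_\zeta$ vanish. In this case $C_\gamma(\kappa_u)$ is a linear combination of logarithms of tame symbols. Its determinations differ by constants, so by $(*)$ it is single-valued, and its differential has no residues.

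Let $Z_{ij}$ be the irreducible hypersurface swept out by the conditions $\ell_i(\zeta) = v_j(\zeta) = 0$, for $\zeta$ general in $X$. For example, $Z_{11}$ is independent of $s_{22}$. In the space of $(s_{11},s_{12},s_{21})$, it is ruled by lines of direction $(1,-f_1/f_2,-g_1/g_2)$. It dominates the plane of the first row and that of the first column, so it involves $s_{12}$ and $s_{21}$. It also involves $s_{11}$, because $f_1g_2/f_2g_1$ is non-constant. Thus each $Z_{ij}$ involves exactly three variables, and the four are distinct.

The tame symbols of $\kappa_u$ at moving points are monomials in the $f_j(a_i)$, $t(\zeta')-a_i$ and $v_j(\zeta)$, where $t(\zeta) = a_i$ and $v_j(\zeta') = 0$. Their zeros and poles lie above the corresponding $Z_{ij}$, or above hypersurfaces involving a single row or column. The variety of such triples $(s,\zeta,\zeta')$ is birational to $X^2 \times \mathbf{A}^2$, so monodromy is transitive on the pairs $(\zeta,\zeta')$. Hence each pair collides along a divisor above $Z_{ij}$. By \eqref{eq nets}, and since $t,y$ generate the function field, no other point of $t^{-1}(a_i)$ is a zero of $v_j$ along this divisor. The functions $t(\zeta')-a_i$ and $v_j(\zeta)$ vanish there to the same order, and occur with opposite exponents. The vanishing of the residue gives $c_\zeta = c_{\zeta'}$.

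So all $c_\zeta$ are equal to some $c$. By Weil reciprocity, the product of the tame symbols of $\kappa_u$ at all moving points is
\[
\Bigl(\frac{(f_1/f_2)(a_1)}{(f_1/f_2)(a_2)}\Bigr)^{\pm\deg t}.
\]
This is non-constant, so $c = 0$.

Now let $\gamma$ be arbitrary. Transport along a loop $\lambda$ of $S$ changes $\gamma$ by $\gamma' = \pm\sum_\zeta(\gamma \cdot \lambda_\zeta)[\zeta]$, where $\lambda_\zeta$ is the loop described by the moving point $\zeta$. The cycle $\gamma'$ again satisfies $(*)$, so all intersection numbers $\gamma \cdot \lambda_\zeta$ vanish. Since $\zeta \colon S \to X$ is dominant, the $\lambda_\zeta$ span the rational homology of the component. Hence $\gamma$ is zero in $H_1(X(\C),\C)$. The coefficient of $\Phi_{\gamma_0}$ therefore vanishes, then so do the $c_\zeta$ by the first part, and finally the $c_u$.
\end{proof}

\section{Smooth values of resultants} \label{sec smooth}

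The aim of this section is to construct a measure on admissible points whose resultants are products of small primes, and to show that any two of these primes behave almost independently.

\subsection{Notation}
Put $h_\nu = \deg H_\nu$. We choose in turn:
\begin{enumerate}
\item an integer $L \ge 10$ such that $|\log|H_\nu|| \le L/2$ on $\Delta$;
\item a large degree $d$;
\item a finite grid $T = T_1 \times \dots \times T_4$, with $|T_i| = n_0$, of points $(s_1,s_2,s_3,P)$ as above but with real coefficients;
\item a small $\epsilon$ with $1/\epsilon \in \Z$, then a large $w$, then a large $Q$.
\end{enumerate}
The notation $o(1)$ refers to the limits $Q \to \infty$, then $w \to \infty$, then $\epsilon \to 0$. Put $\LL = \log Q$ and $W = (w!)^2$. Let $N \sim Q^L$ be a prime, specified below. The polynomials
\[
G_\nu(n) = N^{h_\nu}H_\nu(Wn/N), \qquad G = G_1G_2
\]
have integer coefficients, and are non-zero constants modulo every prime dividing $W$. For $n \in \Z^3$, let $K_\nu(n) = \Q[z]/G_\nu(n,z) = \Q(\alpha_\nu)$. When this is a field, it contains $k$.

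We identify $n_i \in \Z$ with $Wn_i/N$, and a monic $P \in \Z[z]$ with the polynomial whose roots are multiplied by $W/N$. The \emph{cluster} of $\theta \in T$ consists of the integral $x = (n,P)$ whose rescaled coordinates and coefficients are within $\epsilon$ of those of $\theta$. These are admissible points. Let $\Pr$ be the probability which chooses $\theta$ uniformly, and then $x$ uniformly in its cluster. It is a product measure. The coefficient of $z^i$ in $P$ ranges over an interval of length $\asymp N^{d-i}$.

A prime $p$ is \emph{in range} if $\tau = \log(p/Q)$ lies in $[-1,1]$. Let $\psi$ be the uniform probability density on $[-1,1]$. For an ideal $\mathfrak{a}$ of a number field $K$, put
\[
\Lambda_l(\mathfrak{a}) = \varrho(K)\sum_{\gp_1\cdots\gp_l = \mathfrak{a}}\ \prod_j\frac{\log\Nm\gp_j}{2}, \qquad \varrho(K) = \Res_{s=1}\zeta_K(s)\prod_{\gp \mid W}\Bigl(1-\frac{1}{\Nm\gp}\Bigr),
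\]
where the $\Nm\gp_j$ must be primes in range. For our fields, $\Lambda_l \le \LL^{O(1)}$.

\subsection{Products of primes in ray classes}

\begin{proposition} \label{pro hecke}
Given $C$, there is $l_1$ with the following property. Fix $d,l \ge l_1$ and $M > 0$. There is a set $\mathcal{F}$ of at most $\LL^{O(1)}$ integers, independent of $N$, each at most $Q^{O(1)}$ and larger than any fixed power of $\LL$, such that for all $n$ outside a set of probability $O(Q^{-1/20})$, the algebra $K = K_\nu(n)$ is a field and the following holds.

Let $q \le Q^C$ be a multiple of $W\disc K$ divisible by no element of $\mathcal{F}$. Let $\gb \ni q$ be a fractional ideal. Let $\eta_0 \in \gb$ have all its conjugates of size $\asymp N^d$, with $\eta_0\gb^{-1}$ prime to $q$. Then the mean of $\Lambda_l(\eta\gb^{-1})$, over the $\eta \in \eta_0 + q\gb$ whose conjugates are within $N^d\LL^{-M}$ of those of $\eta_0$, is
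\[
\Bigl(\psi^{*l}\bigl(\log\Nm(\eta_0\gb^{-1}) - l\LL\bigr) + o(1)\Bigr)\prod_{\gp \mid q,\ \gp \nmid W}\Bigl(1-\frac{1}{\Nm\gp}\Bigr)^{-1}.
\]
\end{proposition}

\begin{proof}
For a unitary Hecke character $\chi$ of $K$, put $S_K(\chi) = \sum\frac{\log p}{2p}\chi(\gp)$, where $\Nm\gp = p$ is a prime in range. The \emph{size} of $\chi$ is the largest of its archimedean parameters in absolute value. A \emph{class} is an orbit under the twists by $\Nm^{i\R}$. Two pairs $(K,\chi)$ are \emph{linked} if the representations $\Ind\chi$ of the Weil group of $k$ have a common constituent up to such a twist.

\emph{Step 1: a large sieve.} There is $l_0$, depending only on $C$, $L$ and $H$, such that
\begin{equation} \label{eq sieve}
\sum_i|S_{K_i}(\chi_i)|^{2l_0} \le \LL^{O(1)}
\end{equation}
for every family of $Q^{O(1)}$ pairs of bounded degree, with discriminants, conductors and sizes $Q^{O(1)}$, in which each pair is linked to $O(1)$ others.

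To see this, let $\lambda_i$ be the completely multiplicative function on ideals of $k$ given at a prime by the trace of Frobenius on $\Ind\chi_i$, and by $0$ at ramified primes and below a fixed bound. The Dirichlet series of $\lambda_i\bar\lambda_j$ is a product of Hecke $L$-functions of the factors of $K_i \otimes_k K_j$, times a function which is holomorphic and $Q^{O(1)}$ for real part $\ge 3/4$. These $L$-functions are entire for unlinked pairs. By the convexity bound, a smoothed sum of $\lambda_i\bar\lambda_j$ over norms $\asymp Q^{l_0}$ is then at most $Q^{3l_0/4+O(1)}$, with $O(1)$ independent of $l_0$. It is always at most $Q^{l_0}\LL^{O(1)}$. Omitting the ramified primes changes $S_{K_i}(\chi_i)$ by $O(\LL/Q)$. Its $l_0$th power then becomes $\sum a_{\mathfrak{n}}\lambda_i(\mathfrak{n})$, with $a_{\mathfrak{n}}$ independent of $i$ and $\sum|a_{\mathfrak{n}}|^2 \ll Q^{-l_0}\LL^{l_0}$. Duality and Schur's test give \eqref{eq sieve}. We put $\beta = 1/(100l_0)$.

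\emph{Step 2: characters of $k$.} Call $n$ \emph{atypical} for a class of characters of $k$ of conductor $Q^{O(1)}$ if some member $\chi_0$ of size at most $Q^\beta$ violates
\begin{equation} \label{eq base}
|S_K(\chi_0 \circ \Nm_{K/k}) - S_k(\chi_0)| \le Q^{-\beta}.
\end{equation}
For a given class, this has probability $O(Q^{-1/2})$. Indeed, apart from $O(1)$ primes, the number of degree one primes of $K$ above a degree one prime of $k$ in range is the number of roots of $\mathcal{R}_\nu(Wn/N,z)$ modulo that prime. We count it as $0$ if this polynomial vanishes. It depends on $n \bmod p$ and has mean $1+O(p^{-1/2})$ by Lang--Weil. For distinct $p$ the covariances are $O(Q^2/N)$. So the left side of \eqref{eq base} has mean square $O(\LL/Q)$. Now apply Chebyshev's inequality to $Q^{3\beta}$ equally spaced twists.

\emph{Step 3: the other characters.} We claim that outside a set of probability $O(Q^{-1/20})$, every $\chi$ of modulus at most $Q^C$ and size at most $Q^\beta$ either satisfies $|S_K(\chi)| \le 2Q^{-\beta}$, or is $\chi_0 \circ \Nm_{K/k}$ for some $\chi_0$ satisfying \eqref{eq base}.

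Since the generic splitting field is regular, three independent values of $n$ give fields whose Galois closures are linearly disjoint over $k$, except with probability $O(N^{-1/3})$. This is the large sieve bound for thin sets \cite[Chapters 9 and 13]{Ser97}. It is unaffected by the scaling $W/N$, which is invertible modulo the sieving primes.

Suppose the claim fails with probability more than $Q^{-1/20}$. Choose an offending character for each offending $n$, and sample $\lfloor Q^{1/20} \rfloor$ offending points $n_i$ independently. With positive probability, any three Galois closures are linearly disjoint and, by Step 2, no $n_j$ is atypical for the class of a one-dimensional constituent of $\Ind\chi_i$ with $i \neq j$. Then distinct pairs share no one-dimensional constituent up to twist.

Nor can three of them share an irreducible constituent of higher dimension. It would have abelian image on the Weil groups $W_1,W_2,W_3$ of the three Galois closures. The subgroups $W_i \cap W_j$ generate the Weil group of $k$, and any two lie in a common $W_i$, so the whole image would be abelian. Thus \eqref{eq sieve} applies and gives $Q^{1/20-1/50} \le \LL^{O(1)}$, which is absurd.

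\emph{Step 4: Fourier inversion.} Discard also the $n$ atypical for the trivial class. Approximate the archimedean condition from above and below by smooth functions, and expand in Hecke characters modulo $q$. A character $\chi$ contributes $S_K(\chi)^l$ times a Fourier coefficient, which decays rapidly once the size exceeds $\LL^M$. The trivial class gives the stated main term, by \eqref{eq base}, the prime ideal theorem for $k$ and the class number formula. Here the number of $\eta$ is asymptotic to the volume count, because $d$ is large.

The characters of size at most $Q^\beta$ have total measure $Q^{O(1)}$, and larger sizes are negligible. So for large $l$ we may ignore those with $|S_K| \le 2Q^{-\beta}$. The others come from characters $\chi_0$ of $k$ with $|S_K| \le 2|S_k(\chi_0)|$. The conductor of $\chi_0$ divides that of $\Ind\chi$, hence a fixed power $q^c$.

Apply \eqref{eq sieve} over $k$, with one character in each class. If $M'$ is large, it shows that the $\chi_0$ with $|S_k| \le \LL^{-M'}$ or with size above $\LL^{M+1}$ contribute $o(1)$, and that the remaining ones lie in $\LL^{O(1)}$ classes. By the Siegel--Walfisz theorem for Hecke characters \cite{Mit56,Kai}, the non-trivial ones have conductor larger than any fixed power of $\LL$. For each, put in $\mathcal{F}$ the least integer whose $c$th power is divisible by the conductor. These classes then do not occur modulo $q$.
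\end{proof}

The values of $C$ and $M$ will be fixed in the next proof, with $C$ independent of $d$. We choose $N$ dividing no element of the corresponding sets $\mathcal{F}$.

\subsection{The measure}
Let $J = J_1 \sqcup J_2$ with $|J_\nu| = Lh_\nu d$. For $j \in J_\nu$, a \emph{$j$-label} $\gP$ is a prime $p$ in range, together with a zero of $G_\nu$ in $\mathbf{F}_p^4$ at which no partial derivative of $G$ vanishes. We say that $n_i$ \emph{passes through} $\gP$ if it reduces to the $i$th coordinate, and that $P$ does if it vanishes at the last one.

For $I \subset \{1,2,3,4\}$, put $\ee_\gP(x_I) = p^{|I|}$ if all $x_i$ with $i \in I$ pass through $\gP$, and $0$ otherwise. Put $m(\gP) = \frac12p^{-4}\log p$. By Lang--Weil and the prime ideal theorem, the distribution of $\tau$ under $m$ tends to $\psi$.

Let $\Omega$ be the set of $(x,(\gP_j)_{j \in J})$ such that $x = (n,P)$ lies in a cluster and passes through all $\gP_j$, the $p_j$ are distinct, the $G_\nu(n,z)$ are primitive and irreducible, and
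\begin{equation} \label{eq smooth}
\Bigl|\prod_{P(z)=0}G_\nu(n,z)\Bigr| = \prod_{j \in J_\nu}p_j \qquad (\nu = 1,2).
\end{equation}
We give this point the mass $\mu = \Pr(x)\,\varrho(K_1(n))\,\varrho(K_2(n))\prod_j\frac12\log p_j$. Let $\Omega_\theta$ be the part above the cluster of $\theta$.

Put $\lambda_\nu(\theta) = \sum_r\log|H_\nu(\theta^r)|$. For $J' \subset J$ with $|J'| \le 2$, define
\[
\psi_\theta(\tau_{J'}) = \prod_\nu\psi^{*|J_\nu \setminus J'|}\Bigl(\lambda_\nu(\theta) - \sum_{j \in J' \cap J_\nu}\tau_j\Bigr).
\]
By the choice of $L$, this is bounded above and below by positive constants.

\begin{proposition} \label{pro smooth}
Let $|J'| \le 2$. Let $\phi,\phi'$ be functions of $x$ and $\gP_{J'}$, bounded by $1$, each independent of some coordinate of $x$. Then, uniformly,
\[
\int_{\Omega_\theta}\phi\phi'\,d\mu = \sum_{\gP_{J'}}\psi_\theta(\tau_{J'})\ \EE\Bigl[\mathbf{1}_\theta\,\phi\phi'\prod_{j \in J'}m(\gP_j)\,\ee_{\gP_j}(x)\Bigr] + o(1),
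\]
where $\mathbf{1}_\theta$ is the indicator of the cluster.
\end{proposition}

\begin{proof}
All weights are at most $\LL^{O(1)}$, so we may ignore events whose probability is a sufficiently large negative power of $\LL$. Fix $\gP_{J'}$, and put $p_0 = \prod_{j \in J'}p_j$. We may assume that $p_0$ is squarefree and prime to the elements of $\mathcal{F}$. Let $\EE'$ be the mean over the $x$ in the cluster which pass through $\gP_{J'}$. After averaging over $\gP_{J'}$, the law of $n$ has bounded density with respect to $\Pr$.

When $G(n,z)$ is primitive, the left side of \eqref{eq smooth} is the norm of the ideal $P(\alpha_\nu)(1,\alpha_\nu)^{-d}$, and each label singles out a degree one prime $\gp_j$ dividing this ideal. Summing over the labels outside $J'$ gives the weight
\[
\Lambda(x) = \prod_\nu\Lambda_{|J_\nu \setminus J'|}\bigl(P(\alpha_\nu)\gb_\nu^{-1}\bigr), \qquad \gb_\nu = (1,\alpha_\nu)^d\prod_{j \in J' \cap J_\nu}\gp_j,
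\]
which we take to be $0$ for non-primitive or reducible $G_\nu(n,z)$. We have dropped the conditions that the primes be distinct and the partial derivatives be non-zero. They fail with probability $O(1/Q)$, since a non-zero integer $Q^{O(1)}$ has $O(1)$ prime factors in range.

The coefficients of $H$ in $s_4$ vanish together in codimension at least $2$. So $G(n,z)$ is primitive with probability $1-o(1)$, by Ekedahl's sieve. Namely, a prime $w < p \le \LL^2$ contributes $O(p^{-2})$. For larger primes one eliminates the variables one at a time, using that a non-zero integer $Q^{O(1)}$ has $O(\LL)$ prime factors.

By two applications of Cauchy--Schwarz, it suffices to show that $\EE'\prod(\Lambda-\psi_\theta) = o(1)$ on average over $\gP_{J'}$. Here the product is over the four corners of a random rectangle, obtained by sampling two distinct coordinates twice. Let $n^1,\dots,n^b$, with $b \le 4$, be points occurring at corners with the same $P$. Put
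\[
\tilde{G}(z) = \prod_iG(n^i,z), \qquad h = b(h_1+h_2), \qquad q = Wp_0\,|\disc\tilde{G}|\,|c|^{h+3},
\]
where $c$ is the leading coefficient of $\tilde{G}$. Then $q \le Q^C$ with $C$ independent of $d$.

Since the factors of $H$ involve all variables, $q/p_0$ is, up to sign, the value of a non-zero polynomial in the sampled coordinates, whose content divides a fixed power of $WN$. So we may assume that the roots of $\tilde{G}$ are $N\LL^{-M_1}$ apart, with $M_1$ large. Also, a given $r \in \mathcal{F}$ divides $q$ with probability $O(\min(r,N)^{-c'})$ for some $c' > 0$, by the usual bounds for polynomial congruences. So we may assume that Proposition \ref{pro hecke} applies to $q$ and all the $n^i$. We claim that if $\tilde{G}$ is primitive, then
\begin{equation} \label{eq corr}
\EE'_P\prod_i\Lambda(n^i,P) = \bigl(\psi_\theta^b + o(1)\bigr)\prod_{p \mid q,\ p > w}\bigl(1+O(1/p)\bigr).
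\end{equation}

Consider a vector in $\prod_{i,\nu}q\gb_\nu(n^i)$ with all conjugates at most $N^d\LL^{-M}$. It is the vector of values of some $P' \in p_0\Z[z]$ of degree at most $d' = d-h-3$. Indeed, polynomials of degree at most $d'$ surject onto the sections of $\mathcal{O}(d')$ on the divisor of $\tilde{G}$ in $\PP^1_\Z$. This divisor is the spectrum of an order of discriminant $\disc\tilde{G}$, so the sections include $\disc\tilde{G}\cdot\prod(1,\alpha_\nu)^{d'}$. Moreover $c\,(1,\alpha_\nu)$ is integral.

The Lagrange polynomial with the same values has $i$th coefficient at most $N^{d-i}\LL^{-M+O(M_1)}$. Subtracting integer multiples of the $p_0z^i\tilde{G}$, we make $P'$ satisfy the same bound. For large $M$, translation by $P'$ therefore has a negligible effect on the law of $P$. We average over all these translations and apply Proposition \ref{pro hecke} to each factor. If $P(\alpha_\nu)\gb_\nu^{-1}$ has a prime factor dividing $q$, then the weight vanishes on the whole residue class, unless this prime is in range, which has probability $O(1/Q)$. Finally we average over the constant coefficient of $P$, for which each $p \mid q$ with $p > w$ excludes a proportion $O(1/p)$ of the residues. This proves \eqref{eq corr}.

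A squarefree $r \le N^{1/2}$ prime to $WNp_0$ divides $q$ with probability at most $\prod_{p \mid r}O(1/p)$. Expanding the product in \eqref{eq corr}, and using the divisor bound for larger $r$, we see that it tends to $1$ in mean square. Hence $\EE'\prod(\Lambda-\psi_\theta) = o(1)$.
\end{proof}

\subsection{Correlations}
Cut $[-1,1]$ into intervals of length $\epsilon$. For a \emph{proper} subset $I$ of $\{1,2,3,4\}$, we attach to a point of $\Omega$ the following \emph{objects} $a$, with reference masses $m(a)$:
\begin{itemize}
\item the \emph{plain} object $x_I$, of mass $\Pr(x_I)$;
\item the \emph{coarse} $j$-object $(x_I,\text{interval containing }\tau_j)$, of mass $\Pr(x_I)\,\epsilon/2$;
\item the \emph{fine} $j$-object $(x_I,\gP_j)$, of mass $\Pr(x_I)\,m(\gP_j)\,\ee_{\gP_j}(x_I)$.
\end{itemize}
We consider all objects of positive reference mass. The \emph{type} of an object records $I$, the kind, and $j$. We write $B \le A$ if objects of type $B$ are obtained from those of type $A$ by forgetting data. Any two types $A,B$ have a greatest lower bound $A \wedge B$.

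For objects $a,b$ of types $A,B$ with the same image $c$ of type $A \wedge B$, put
\[
m_\theta(a,b) = \psi_\theta\cdot\Pr(\theta \mid a,b)\cdot\frac{m(a)\,m(b)}{m(c)},
\]
and put $m_\theta(a,b) = 0$ if the images differ. Here $\psi_\theta$ is evaluated at the midpoints of the intervals determined by $a,b$, and $\Pr(\theta \mid a,b)$ is the probability of the cluster given the coordinates occurring in $a,b$.

\begin{proposition} \label{pro pairs}
For functions $\phi,\phi'$ of objects of types $A,B$, bounded by $1$, we have uniformly
\[
\int_{\Omega_\theta}\phi\phi'\,d\mu = \sum_{a,b}m_\theta(a,b)\,\phi(a)\,\phi'(b) + o(1).
\]
\end{proposition}

\begin{proof}
Start from Proposition \ref{pro smooth}. A coordinate occurring in neither type can be summed out by the Chinese remainder theorem. This settles the case of two fine types with the same $j$. In the other cases, we must remove the factors $\ee_{\gP}(x_i)$ for which $\gP$ and $x_i$ do not belong to a common fine object.

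Let $I_0 \subset I$ be proper subsets, fix $x_{I_0}$, and let $c(\gP')$ be bounded. Then
\begin{equation} \label{eq drop}
\sum_{\gP'}c(\gP')\,m(\gP')\,\ee_{\gP'}(x_{I_0})\bigl(\ee_{\gP'}(x_{I \setminus I_0}) - 1\bigr)
\end{equation}
has mean square $O(\LL/Q)$ on a cluster, even if $x_{I \setminus I_0}$ is conditioned to pass through another label. Indeed, at most $O(p'^{\,3-|I|})$ labels above $p'$ pass through $x_I$, because the partial derivatives do not vanish. So the contribution of $p'$ is $O(\LL/Q)$. It has mean zero modulo $p'$, and distinct primes are independent up to $O(Q^3/N)$.

For two fine types $(I,j)$ and $(I',j')$, fix $x_{I \cap I'}$ and the labels $\gP,\gP'$. The expectation is then the product of a bounded mean over $x_{I \setminus I'}$ and a bounded mean over $x_{I' \setminus I}$. Taking the second as $c(\gP')$ in \eqref{eq drop} removes $\ee_{\gP'}$ from the first. We then remove $\ee_\gP$ from the second in the same way. Plain types are treated likewise. For a coarse type we argue interval by interval, and use \eqref{eq drop} once more with $I_0 = \emptyset$ if its label occurs in no fine object.
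\end{proof}

\section{Constructing the elements in $K_4$} \label{sec construction}

Let $\gamma_0$ be as in Proposition \ref{pro monodromy}. Let $E'$ be the complex span of the $\log u$ and of the $\Phi_{[\zeta]}$ with $\zeta$ moving, and let $E = E' \oplus \C\Phi_{\gamma_0}$. An element $c = (c_0,\dots,c_d)$ of $\mathcal{E} = \C \oplus E^d$ is evaluated by $\langle c,x\rangle = c_0 + \sum_rc_r(x^r)$. Put $\mathcal{E}' = \C \oplus (E')^d$ and $\Phi = (0,\Phi_{\gamma_0},\dots,\Phi_{\gamma_0})$, so that $\Phi \notin \mathcal{E}'$. The main result of this section is the following.

\begin{theorem} \label{thm additive}
Let $d$ be large in terms of $H$ and $\Delta$. There do not exist a degenerate function $c$ with values in $\mathcal{E}'$ and homomorphisms $\varphi_{\hat{x}_i} \colon \mathcal{A}(\hat{x}_i)^\times \to \C$ such that every admissible point satisfies
\begin{equation} \label{eq additive}
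\langle\Phi + c(x),x\rangle + \sum_{i=1}^4\varphi_{\hat{x}_i}(\varepsilon_i(x)) = 0.
\end{equation}
\end{theorem}

No continuity or growth condition is imposed on $c$ or on the $\varphi_{\hat{x}_i}$.

\subsection{Choice of the grid}

\begin{lemma} \label{lem grid}
There is a grid $T$ such that the only degenerate function $c \colon T \to \mathcal{E}$ with $\langle c(\theta),\theta\rangle = 0$ for all $\theta$ is $c = 0$.
\end{lemma}

\begin{proof}
Take $n_0 > 4\dim\mathcal{E}$, and index the grid by $\{1,\dots,n_0\}^4$. The degenerate functions form a space of dimension less than $n_0^4$. So the linear forms $c \mapsto \langle c(\theta),\theta\rangle$, which depend holomorphically on the grid, are linearly dependent. By symmetry, on a general grid each of them lies in the span of the others.

Fix $\theta$ and $r$, and move the four coordinates of $\theta^r$ along a meridian. Every other evaluation point has a coordinate which stays fixed. Its singularities thus lie on a cylinder, and its contribution returns to its initial value. The linear dependence persists under continuation, so the period of $c_r(\theta)$ also lies in the span of our forms. For a solution $c$, all these periods vanish. By Proposition \ref{pro monodromy}, $c_r(\theta) = 0$ for $r \ge 1$, and then $c_0(\theta) = 0$. Injectivity is the non-vanishing of a holomorphic minor, so it holds for a general real grid.
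\end{proof}

We use this grid in Section \ref{sec smooth}. Let $\theta(x)$ be the centre of the cluster of $x$. Choose at random one value in each cluster of each coordinate, apply the lemma, and average. This shows that every degenerate $\mathcal{E}$-valued function satisfies
\begin{equation} \label{eq gridgap}
\EE|c(x)|^2 \ll \EE|\langle c(x),\theta(x)\rangle|^2.
\end{equation}
Here and below, implied constants are independent of $\epsilon,w,Q$.

\subsection{Passing to unbounded functions}
Proposition \ref{pro pairs} concerns bounded functions. We extend it to all functions by deleting a small part of $\Omega$. Write $\|\phi\|^2 = \sum m(a)|\phi(a)|^2$.

\begin{lemma} \label{lem prune}
There is $\Omega' \subset \Omega$ with $\mu(\Omega \setminus \Omega') = o(1)$ and the following property. Call an object \emph{retained} if it is attached to a point of $\Omega'$. For $\phi,\phi'$ supported on retained objects,
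\[
\int_{\Omega' \cap \Omega_\theta}\phi\phi'\,d\mu = \sum_{a,b}m_\theta(a,b)\,\phi(a)\,\phi'(b) + o(\|\phi\|\,\|\phi'\|).
\]
\end{lemma}

\begin{proof}
Let $\eta_0 = o(1)$ bound the errors in Proposition \ref{pro pairs}, and let $\eta = \eta_0^\beta$ with $\beta > 0$ small in terms of the number of types. We identify objects with their fibres in $\Omega$, and construct sets $D_A$ of deleted objects.

First delete the $a$ for which $\mu(a)/\sum_\theta m_\theta(a,a) \notin [\frac12,2]$. By the case $A = B$ of Proposition \ref{pro pairs}, they have mass $O(\eta_0)$. Redefine $m_\theta(a,b) = 0$ if $a$, $b$ or their common image $c$ is among them. The errors remain $O(\eta_0)$, and now
\begin{equation} \label{eq domination}
\sum_\theta m_\theta(a,b) \le C_0\,\mu(a)\mu(b)/\mu(c).
\end{equation}

Next, for each $A,B,\theta$, consider the pairs of sets of objects $(S,S')$ on whose product $\mu|_{\Omega_\theta}$ and $m_\theta$ differ by more than $\eta(\mu(S)+\mu(S'))$. Take a maximal family of such pairs with the $S$ disjoint and the $S'$ disjoint, and delete all these sets. Apply Proposition \ref{pro pairs} to $\sum\pm\mathbf{1}_S$ and $\sum\pm\mathbf{1}_{S'}$, with independent random signs for the $S$, and with the sign of $S'$ chosen to make the discrepancy of its pair positive. Taking the expectation shows that the deleted mass is $O(\eta_0/\eta)$.

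Finally, apply the following rules as long as possible. Add $a$ to $D_A$ if
\begin{enumerate}
\item for some $B > A$, the set $D_B$ has relative $\mu$-density more than $\eta$ in $a$; or
\item for some $B$ not comparable with $A$, the set $D_B$ has density more than $(C_0+1)\eta$ in $a$, but at most $\eta$ in the image $c$ of $a$ of type $A \wedge B$.
\end{enumerate}
Fix $A,B$, and let $S$ be the set added by rule (2). Inside each $c$, take $D_B$ as it was at the last application of this rule there, and let $S'$ be the union of these sets. Then $\mu(S \cap S') \ge (C_0+1)\eta\mu(S)$, while \eqref{eq domination} bounds the model mass of $S \times S'$ by $C_0\eta\mu(S)$. Hence $\mu(S) \ll \eta_0/\eta$. Rule (1) adds mass at most $\eta^{-1}\sum_{B>A}\mu(D_B)$. By descending induction on $A$, all the $D_A$ have mass $o(1)$.

Let $\Omega'$ consist of the points with no deleted object. Since neither rule applies, a retained object loses only a proportion $O(\eta)$ of its mass. By Schur's test, integrating over $\Omega$ instead of $\Omega'$ costs $O(\eta\|\phi\|\|\phi'\|)$. On $\Omega$, we may assume $\phi,\phi' \ge 0$, both of norm $1$, and integrate over the level sets $\{\phi > r\}$ and $\{\phi' > r'\}$. When $\eta^{1/2} \le r'/r \le \eta^{-1/2}$ we use the discrepancy bound given by maximality. Otherwise we use that both measures have marginals $O(\mu)$. The total error is $O(\eta^{1/2})$.
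\end{proof}

\subsection{Proof of Theorem \ref{thm additive}}
Assume that \eqref{eq additive} holds, and restrict it to $\Omega$. Passing to the integral coordinates multiplies the $\varepsilon_i$ by constants, which only changes $c$.

\emph{Decomposition into places.} By Dirichlet's unit theorem, each $\varphi_{\hat{x}_i}$ is a linear combination of the $\log|\cdot|_v$ over all places of $\mathcal{A}(\hat{x}_i)$. By \eqref{eq factor} and its analogue for the $v_j$, the archimedean places can be absorbed in $c$.

At a finite place, $v(\varepsilon_i(x))$ is the sum of a multiple of $\min(0,v(\alpha))$, which depends only on $\hat{x}_i$, and of the valuation of an integral ideal. By Gauss's lemma and \eqref{eq smooth}, the norm of this ideal divides $\prod p_j$. For each $j$, the integral model of $\mathcal{A}(\hat{x}_i)$ cut out by $G$ has a local ring at $\gP_j$ whose quotient by $\varepsilon_i(x)$ is $\mathbf{F}_{p_j}$. This local ring is therefore a discrete valuation ring. It defines a place, depending only on $(\hat{x}_i,\gP_j)$, at which $\varepsilon_i(x)$ has valuation $1$. These places exhaust the norm. So on $\Omega'$ we have an identity
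\begin{equation} \label{eq rep}
\langle\Phi + c(x),x\rangle + \sum_A\phi_A = 0, \qquad c = \sum_Ic_I(x_I),
\end{equation}
where $A$ runs over the coarse and fine types, and the $c_I$ take values in $\mathcal{E}'$. We always extend functions by zero outside the retained objects.

Let $\mm$ be the infimum of $1 + \sum\|c_I\| + \sum\|\phi_A\|$ over all identities \eqref{eq rep}. Starting from one of norm at most $2\mm$, we will produce one of norm $o(\mm)$, which is absurd. We use repeatedly that a degenerate function on a product probability space is an orthogonal sum of functions of the $x_I$, with $I$ proper (Hoeffding's decomposition).

\emph{Separating the primes.} Let $b$ be a retained coarse object. Apply Lemma \ref{lem prune} to $\mathbf{1}_b$ and to the indicator of the retained fine objects above $b$, which agree on $\Omega'$. It shows that these fine objects have total reference mass $(1+o(1))m(b)$. So, moving averages into the coarse terms, we may assume that the average of each fine $\phi_A$ over the labels in each interval has norm $o(\mm)$. All norms remain $O(\mm)$.

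Let $\Theta_j(x,\gP_j)$ be the sum of the fine $j$-terms, and $\Theta_j'(x,\tau_j)$ the sum of the coarse ones. Let $\sigma_\theta$ be the multiple of Lebesgue measure on the slice
\[
\Bigl\{\tau \in [-1,1]^J : \sum_{j \in J_\nu}\tau_j = \lambda_\nu(\theta) \text{ for } \nu = 1,2\Bigr\}
\]
whose marginals have densities $\psi_\theta(\tau_{J'})\prod_{j \in J'}\psi(\tau_j)$.

In the evaluation in \eqref{eq rep}, replace $x$ by $\theta(x)$, at a cost $O(\epsilon\mm)$. Integrate the squared absolute value over $\Omega'$, using Lemma \ref{lem prune}. Under $m_\theta$, a fine $j$-term pairs with any term that is not a fine $j$-term only through the averages just made small. Therefore
\begin{equation} \label{eq energy}
\sum_j\sum_{\gP}m(\gP)\,\EE\bigl[\psi_\theta\,\ee_\gP(x)\,|\Theta_j|^2\bigr] + \EE\int\Bigl|\langle\Phi + c(x),\theta\rangle + \sum_j\Theta_j'\Bigr|^2d\sigma_\theta = o(\mm^2),
\end{equation}
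where $\theta = \theta(x)$. For fixed $\gP$, the measure $\ee_\gP\Pr$ is a product measure and $\Theta_j$ is degenerate. So we can rewrite the fine terms with total norm $o(\mm)$.

\emph{The coarse terms.} Consider the quadratic form $\int|a + \sum_jF_j(\tau_j)|^2d\sigma_\theta$ on $\C \oplus L^2([-1,1])^J$. Its operator is an invertible multiplication operator plus a compact one, so it is bounded below on the orthogonal complement of its kernel. On the kernel, differentiating along the slice gives $F_j'(\tau_j) = F_{j'}'(\tau_{j'})$ as distributions, for $j,j'$ in the same $J_\nu$. So there $F_j = a_j + b_\nu\tau$ for $j \in J_\nu$.

Project $(\Theta_j'(x,\cdot))_j$ orthogonally onto the space of such tuples. We get degenerate functions $a_j(x),b_\nu(x)$ of norm $O(\mm)$. By \eqref{eq energy}, $\Theta_j' - a_j - b_\nu\tau_j$ has mean square $o(\mm^2)$. It can be written with coarse and fine terms of norm $o(\mm)$: replace $\tau_j$ by the midpoint of its interval, and regard the difference, of norm $O(\epsilon\mm)$, as fine.

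By \eqref{eq smooth}, on $\Omega$ we have exactly
\[
\sum_{j \in J_\nu}\tau_j = \sum_r\log|H_\nu(x^r)| + h_\nu d\log(N/Q^L).
\]
Since $H_\nu$ is a constant times a product of the $u$, the right side is the evaluation of an element of $\mathcal{E}'$. So $\sum_j(a_j + b_\nu\tau_j)$ can be absorbed in $c$.

\emph{The archimedean terms.} We now have an identity \eqref{eq rep} with $\|\phi_A\| = o(\mm)$ and $\|c_I\| = O(\mm)$. By Lemma \ref{lem prune}, it gives $\EE|\langle\Phi + c(x),\theta(x)\rangle|^2 = o(\mm^2)$. By \eqref{eq gridgap}, and since $\Phi \notin \mathcal{E}'$, we get $1 + \EE|c|^2 = o(\mm^2)$. Replacing the $c_I$ by the Hoeffding components of $c$ yields an identity of norm $o(\mm)$. \qed

\subsection{Proof of Theorem \ref{thm 4term}}
Suppose that \eqref{eq reg} is not surjective. Then its image is killed by a real cycle $\gamma_1$ with non-zero class in $H_1(X(\C),\R)^+$. Choose $\Delta$ for this cycle, and then $d$ as in Theorem \ref{thm additive}.

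Let $\sum\mathsf{w}_x[x]$ be balanced, put $\xi = \sum\mathsf{w}_x\xi(x)$, and assume that $D(\Res_\zeta\xi) = 0$ for all $\zeta \in X(\C)$. By Corollary \ref{cor cocycle}, $\xi$ is a real combination of cocycles over some Galois extension $k'/k$, and it is Galois invariant. Its residues lie in Bloch groups tensored with $\R$, and their dilogarithms vanish at every embedding. By the theorems of Suslin and Borel, they are zero. So $\xi$ is a real combination of cocycles without residues. Theorem \ref{thm DJ} over $k'$, followed by the transfer to $k$, gives $\int_{\gamma_1}\rho(\xi) = 0$.

The linear form $[x] \mapsto \int_{\gamma_1}\rho(\xi(x))$ therefore factors through the conditions we imposed. That is, there are homomorphisms $\varphi_{\hat{x}_i}$, a degenerate function $c_0$ and a function $\beta \colon X(\C) \to \R$ such that every admissible point satisfies
\[
\int_{\gamma_1}\rho(\xi(x)) + \sum_\zeta\beta(\zeta)\,D(\Res_\zeta\xi(x)) + c_0(x) + \sum_i\varphi_{\hat{x}_i}(\varepsilon_i(x)) = 0.
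\]
Apply Proposition \ref{pro Phi} at each $x^r$. A moving point depends on a single row or column of $x^r$, so its coefficient $\beta(\zeta)$ is degenerate. The terms at the fixed points change $\gamma_1$ by a combination of small circles. Let $\gamma$ be the resulting cycle, and put $\gamma_0 = \frac12(\gamma+\bar\gamma)$, which is homologous to $\gamma_1$.

It remains to check that multiplying by $\beta(\zeta)$ preserves the degeneracy of the error terms in Proposition \ref{pro Phi}. Let $\zeta$ be a zero of $v_1$, the other cases being symmetric, and fix the first column. For $u = a_1-a_2$, the function $C_{[\zeta]}(\kappa_u)$ is a sum of a function of $s_{12}$ and a function of $s_{22}$. The same holds for $u = b_1-b_2$, where the tame symbol is $1$ or $U(\zeta)^{\pm1}$. On the disc around $\zeta$, the only symbols of $\delta\xi$ which can involve both $s_{12}$ and $s_{22}$ outside a constant $u$ are those containing $v_2$ or $y-b_2$, and none of these contains $v_1$ or $y-b_1$. All their entries are invertible on the disc. We may therefore compute the derivative of $D(\Res_\zeta\xi)$ by Lemma \ref{lem fibre} with the circle shrinking to $\zeta$, where these symbols contribute nothing. The remaining degenerate symbols, and the limits of the $b_{[\zeta]}(\kappa_u)$, are sums of terms independent of $s_{12}$ or of $s_{22}$. The proof of Proposition \ref{pro Phi} now applies with differences in these two variables only. It gives a holomorphic $\Phi'_\zeta$ for which the error coefficients are sums of terms independent of $s_{12}$ or of $s_{22}$. These remain degenerate after multiplication by $\beta(\zeta)$.

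The form $d\Phi'_\zeta$ is again $\omega_{[\zeta]}$ plus a combination of the $p_I^*\omega_{[\zeta]}$ with $I \neq \emptyset$. So $\Phi'_\zeta$ has the same continuation properties and the same periods as $\Phi_{[\zeta]}$. These are the only properties of $\Phi_{[\zeta]}$ used in Theorem \ref{thm additive}, which thus holds with the $\Phi'_\zeta$ in the definition of $E'$. Our identity has the form \eqref{eq additive}, a contradiction. \qed

\section{Perspectives} \label{sec persp}

\subsection{Higher gonality}
The hypothesis on $X$ is used only to write down the family $\xi(s)$. Sections \ref{sec smooth} and \ref{sec construction} place no restriction on the degrees of the resultants, so it is natural to look for similar families attached to equations with more terms. The method of Proposition \ref{pro septic} stops at degree $7$, because the alternating group $\mathfrak{A}_8$ acts faithfully on no rationally connected threefold \cite{Pro12}.

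\subsection{Explicit elements}
Our proof gives no useful bound on the number of terms in the cocycles. However, being balanced is a linear condition, which can be tested on any finite set of admissible points. A computer search might produce small elements, whose regulators could be compared with $L(X,3)$, as is done for modular curves in \cite{Bru}.

\end{document}
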